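\documentclass{amsproc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\QM}{\mathrm{QM}}
\newcommand{\Conf}{\mathrm{Conf}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Rigidity and conformal dimension]{Quasi-isometric rigidity of hyperbolic groups that attain their conformal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a hyperbolic group whose boundary attains its Ahlfors regular conformal dimension $Q>1$. We prove that $G$ acts geometrically either on a real or complex hyperbolic space, or on a space all of whose quasi-isometries lie at finite distance from isometries. If $G$ is a right-angled Coxeter group with no geometric action on a real hyperbolic space, we deduce that every group quasi-isometric to $G$ is virtually special.
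\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the quasi-isometries of hyperbolic groups, and of hyperbolic right-angled Coxeter groups (RACGs) in particular. Among the groups whose boundaries attain their conformal dimension, we determine exactly which are rigid.

Call a metric space \emph{rigid} if each of its self quasi-isometries lies at finite distance from an isometry. Real and complex hyperbolic spaces are not rigid. Quaternionic hyperbolic spaces and the Cayley plane are rigid by Pansu \cite{Pa}. Fuchsian buildings with cocompact lattices are rigid by Bourdon--Pajot \cite{BP00} and Xie \cite{Xie}. Bounds and Xie \cite{BX} used the last result to show that the RACG of a finite thick generalized $m$-gon, $m\ge3$, acts geometrically (properly, cocompactly and by isometries) on a rigid space.

These theorems are proved by analysis on the boundary, in a metric of least possible dimension. A compact metric space is \emph{$Q$-regular} if each ball of radius $r$, up to the diameter, has $Q$-dimensional Hausdorff measure comparable to $r^Q$. The \emph{conformal dimension} of a hyperbolic group $G$ is the infimum of those $Q$ for which $\partial G$ is quasisymmetric to a $Q$-regular space. It is \emph{attained} if the infimum is a minimum. We show that attainment alone is enough for rigidity, with only the two classical exceptions.

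\begin{theorem}\label{main}
Let $G$ be a hyperbolic group that attains its conformal dimension $Q>1$. Then one of the following holds.
\begin{enumerate}
\item $G$ acts geometrically on a real or complex hyperbolic space $X$.
\item $G$ acts geometrically on a rigid space $X$, which is a quaternionic hyperbolic space, the Cayley plane, or a connected locally finite graph.
\end{enumerate}
\end{theorem}

There is no assumption on the topological dimension of $\partial G$, on the size of $Q$, or on the rank of the Cheeger cotangent bundle. The theorem describes the whole quasi-isometry class of $G$.

\begin{corollary}\label{cor1}
Let $G$ and $X$ be as in Theorem \ref{main}. A finitely generated group is quasi-isometric to $G$ if and only if it acts geometrically on $X$.
\end{corollary}

For a RACG $W_\Gamma$ the reflections give more.

\begin{corollary}\label{cor2}
Suppose that $W_\Gamma$ is hyperbolic, attains its conformal dimension $Q>1$, and has no geometric action on a real hyperbolic space. Then $W_\Gamma$ acts geometrically on a rigid graph. Every finitely generated group quasi-isometric to $W_\Gamma$ acts geometrically on a CAT($0$) cube complex and is virtually special. In particular it is linear and residually finite.
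\end{corollary}

Here is the idea of the proof. Blowing up Cheeger coordinates produces harmonic maps $\partial G\setminus\{a\}\to\R^k$ with conformal differential, which we call frames. Blowing up a quasi-M\"obius map produces a map that is linear with respect to two frames, and the matrices that occur form a group $L$. The main difficulty is that $L$ might be infinite and discrete. We exclude this by comparing two frames with different poles $a$. Harnack's inequality, applied at a point where their level sets touch, shows that $L\cap O(k)$ is transitive on lines (Proposition \ref{trans}). One non-conformal map then yields a one-parameter family of them, and this forces $G$ to be a lattice in a Lie group, up to a finite kernel.

We now describe the closest earlier work. Bonk and Kleiner \cite{BK05} proved that under our hypothesis $\partial G$ is a Loewner space, and that $G$ is Kleinian if in addition $\partial G$ is a $2$-sphere. The program of extending Mostow rigidity to Loewner boundaries through their differentiable structure is due to Kleiner \cite{Kl}; see also Bourdon's survey \cite{Bou}. The invariant conformal structure of Section 3.1 belongs to that program and goes back to Sullivan and Tukia \cite{Su,Tu}. The harmonicity of blow-ups is due to Cheeger \cite{Ch}. Zooming in with the group and then moving the pole is familiar from Schwartz \cite{Sch}. The proofs in \cite{Pa,BP00,Xie} use an explicit model of the boundary, and Section 4 replaces that model. For recent rigidity theorems under other hypotheses see \cite{GSWW,HL}.

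We do not treat groups that fail to attain their conformal dimension, and we do not construct new groups that attain it. The published examples known to us are lattices in rank one symmetric spaces and in Fuchsian buildings \cite{BP99,Bou}. Many other Coxeter groups satisfy the weaker combinatorial Loewner property \cite{BoK}, but for general self-similar spaces this does not imply attainment \cite{AE}.

Section 2 collects background. Section 3 constructs frames and the group $L$. Theorem \ref{main} and Corollary \ref{cor1} are proved in Section 4, and Corollary \ref{cor2} in Section 5.

\section{Preliminaries}

Throughout, $G$ is as in Theorem \ref{main}. We write $Z$ for $\partial G$ with a $Q$-regular metric $d$ realizing the conformal dimension, and $\mu$ for its Hausdorff measure. For a homeomorphism $f$ and a measure $m$, put $f^*m(E)=m(fE)$.

\subsection{Quasi-M\"obius maps}
A homeomorphism is \emph{$\eta$-quasi-M\"obius} if it takes each quadruple of metric cross-ratio $t$ to one of cross-ratio at most $\eta(t)$. Here $\eta$ is a homeomorphism of $[0,\infty)$. Let $\QM$ be the group of all quasi-M\"obius homeomorphisms of $Z$, with the topology of uniform convergence. Quasi-isometries of $G$ induce elements of $\QM$. Two quasi-isometries inducing the same element are at a distance bounded in terms of their constants \cite{Pau}.

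The group $G$ acts on $Z$ by uniformly quasi-M\"obius maps, without a global fixed point, and properly and cocompactly on distinct triples. Call a sequence $g_n\in G$ \emph{collapsing with pole $a$ and limit $x$} if $g_n\to x$ locally uniformly on $Z\setminus\{a\}$. In that case $g_n^{-1}\to a$ locally uniformly on $Z\setminus\{x\}$. The following facts are standard; see \cite{BK02b}.

\begin{enumerate}
\item[(B1)] The $\eta$-quasi-M\"obius homeomorphisms form a closed set. Those taking a fixed triple to a $\delta$-separated triple form a compact set. Hence, for any sequence $f_n$ of $\eta$-quasi-M\"obius homeomorphisms, there are $h_n\in G$ such that $h_nf_n$ subconverges in $\QM$.
\item[(B2)] A collapsing sequence with pole $a$ is uniformly quasisymmetric on each compact subset of $Z\setminus\{a\}$.
\item[(B3)] For each $x\in Z$ there are $r_n\to0$ and a collapsing sequence $g_n$, with limit $x$ and some pole $b$, such that every ball $B$ with $b\notin\overline B$ satisfies
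\[ g_nB\subset B(x,C_Br_n),\qquad \mu(g_nB)\ge r_n^Q/C_B \]
for large $n$. We call $(g_n,r_n)$ a \emph{zoom at $x$}.
\end{enumerate}
For (B3), take a triple containing $x$ whose mutual distances are comparable to $r_n$, and let $g_n^{-1}$ move it to a uniformly separated triple.

\subsection{Analysis on the boundary}
By \cite[Theorem 1.3]{BK05}, $Z$ is a $Q$-Loewner space. It is therefore quasiconvex and linearly locally connected \cite{HK}, so $Z\setminus\{a\}$ is connected for each $a$. It supports a $(1,p)$-Poincar\'e inequality for some $p<Q$ \cite{HK,KZ}. For an open set $\Omega$, let $\F(\Omega)$ be the space of continuous functions in the Sobolev space $N^{1,Q}_{\rm loc}(\Omega)$. We use four groups of known results.

\smallskip
(A1) \emph{Differentials} \cite{Ch}. There is a measurable normed vector bundle $(T^*Z,|\cdot|_0)$ of bounded rank, spanned by the differentials of countably many Lipschitz functions. Each $u\in\F(\Omega)$ has a differential $du$, and $|du|_0$ is its minimal weak upper gradient. The operator $d$ is linear and obeys the product and chain rules. Also $du=0$ a.e.\ on each level set of $u$, and $du=0$ implies that $u$ is locally constant. If $u_n\to u$ locally uniformly and $du_n$ is bounded in $L^Q_{\rm loc}$, then $u\in\F(\Omega)$ and $du_n\to du$ weakly. Lipschitz functions are dense in $N^{1,Q}(Z)$.

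\smallskip
(A2) \emph{Quasi-M\"obius maps are quasiconformal} (\cite[\S7]{HK}, \cite{HKST}). An $\eta$-quasi-M\"obius $f$ preserves null sets and the class $\F$. If $J_f$ is the density of $f^*\mu$, then
\[ |d(u\circ f)|_0\le C(\eta)\,J_f^{1/Q}\,|du|_0\circ f\quad\text{a.e.} \]
Moreover $J_f$ is an $A_\infty$ weight, and this estimate is local. That is, there is $\sigma=\sigma(Z)\ge2$ such that if $f$ is $\eta'$-quasisymmetric on $\sigma B$, then for Borel sets $E\subset B$
\begin{equation}\label{Ainf}
C^{-1}\Big(\frac{\mu(E)}{\mu(B)}\Big)^{C}\le\frac{\mu(fE)}{\mu(fB)}\le C\Big(\frac{\mu(E)}{\mu(B)}\Big)^{1/C},\qquad C=C(\eta').
\end{equation}

\smallskip
(A3) \emph{A one-sided converse.} If $f\in\QM$ satisfies $\int|d(u\circ f)|_0^Q\,d\mu\le C\int|du|_0^Q\,d\mu$ for all $u\in\F(Z)$, then $f$ is $\eta$-quasi-M\"obius with $\eta$ depending only on $C$ and $Z$.

Indeed, in a Loewner space two continua have small capacity exactly when their relative distance is large \cite[\S3]{HK}. So $f^{-1}$ takes relatively distant continua to relatively distant continua, quantitatively. In a linearly locally connected doubling space this gives the quasi-M\"obius condition \cite[\S\S2--3]{BK02a}.

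\smallskip
(A4) \emph{Quasiminimizers} \cite{KS}. A function $u\in\F(\Omega)$ is a \emph{quasiminimizer} if
\[ \int_{\{\psi\ne0\}}|du|_0^Q\,d\mu\le C_0\int_{\{\psi\ne0\}}|du+d\psi|_0^Q\,d\mu \]
for all Sobolev functions $\psi$ with compact support in $\Omega$. Quasiminimizers satisfy uniform local H\"older estimates. After enlarging $\sigma$, on every small ball with $\sigma B\subset\Omega$ they satisfy
\begin{equation}\label{osc}
C^{-1}\int_{\frac12B}|du|_0^Q\,d\mu\le\osc(u,B)^Q\le C\int_{\sigma B}|du|_0^Q\,d\mu .
\end{equation}
If $u\ge0$ on $\sigma B$, then Harnack's inequality $\sup_Bu\le C\inf_Bu$ holds. The constant $C$ depends only on $C_0$ and $Z$. The left half of \eqref{osc} is Caccioppoli's inequality. The right half combines local boundedness with the Poincar\'e inequality. No power of the radius appears because $\mu$ is $Q$-regular.

\subsection{Right-angled Coxeter groups}
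The RACG $W_\Gamma$ of a finite simplicial graph $\Gamma$ has one involutory generator for each vertex and one commutation relation for each edge. Its Cayley graph is the $1$-skeleton of a CAT($0$) cube complex, the Davis complex \cite{Dav}. Each hyperplane is fixed by a \emph{reflection}, a conjugate of a generator, which exchanges its two sides.

Suppose $W_\Gamma$ is hyperbolic, and let $M$ be the limit set of the hyperplane of a reflection $r$. Then $r$ fixes $M$ pointwise, and $\partial W_\Gamma\setminus M=U\sqcup rU$ with $U$ open. If $r$ is a generator, then $M$ is also the limit set of the convex subgroup generated by the neighbors of $r$ in $\Gamma$.

\section{Frames on the boundary}

In this section we construct the frames and show that the derivatives of all quasi-M\"obius maps, written in frames, lie in a single group of matrices.

\subsection{The conformal group}
Apply (A2) to $f$ and $f^{-1}$, and to rational linear combinations of countably many functions. It follows that each $f\in\QM$ has, for a.e.\ $x$, a linear isomorphism $\Delta_f(x):T^*_{f(x)}Z\to T^*_xZ$ with
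\[ d(u\circ f)(x)=J_f(x)^{1/Q}\,\Delta_f(x)\,du(f(x)). \]
These isomorphisms obey the chain rule, and $\Delta_f^{\pm1}$ is bounded in terms of $\eta$.

Choose a measurable inner product on $T^*Z$ that is uniformly comparable to $|\cdot|_0$. Its images under the maps $\Delta_g(x)$, $g\in G$, form a bounded set in the symmetric space of inner products on $T_x^*Z$. Let $\langle\cdot,\cdot\rangle$ be the circumcenter of this set, with norm $|\cdot|$. Then $|\cdot|$ is measurable and uniformly comparable to $|\cdot|_0$, and each $\Delta_g$ is an isometry a.e.

Put $\E_u=|du|^Q\mu$. Thus $\E_{u\circ g}=g^*\E_u$ for $g\in G$. By (A1), $\int\varphi\,d\E_u$ is lower semicontinuous under locally uniform convergence of $u$, for continuous compactly supported $\varphi\ge0$. For $f\in\QM$ define
\[ K(f)=\operatorname{ess\,sup}\max\big(\|\Delta_f\|,\|\Delta_f^{-1}\|\big),\qquad \QM_K=\{f:K(f)\le K\},\qquad \Conf=\QM_1. \]
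Then $K(f^{-1})=K(f)$ and $K(ff')\le K(f)K(f')$. So $\Conf$ is a group, and it contains the image of $G$.

\begin{lemma}\label{closed}
Each $\QM_K$ is uniformly quasi-M\"obius, closed and locally compact. If $f\in\QM$ is not the identity, then its $G$-conjugates lie in no compact subset of $\QM$.
\end{lemma}

\begin{proof}
Uniformity is (A3). A map $f$ lies in $\QM_K$ exactly when $\E_{u\circ f}\le K^Qf^*\E_u$ for all $u\in\F(Z)$ and the same holds for $f^{-1}$. These inequalities pass to limits by lower semicontinuity. Local compactness now follows from (B1).

If $f(x)\ne x$, take a zoom at $x$, with pole $b$. Then $g_n^{-1}fg_n\to b$ pointwise on $Z\setminus\{b\}$, so no subsequence converges to a homeomorphism.
\end{proof}

Call $u\in\F(\Omega)$ \emph{harmonic} if no compactly supported perturbation lowers its energy. Equivalently,
\[ \int|du|^{Q-2}\langle du,d\psi\rangle\,d\mu=0 \]
for all Sobolev $\psi$ with compact support in $\Omega$. By density it is enough to test Lipschitz $\psi$. Harmonic functions are quasiminimizers with a uniform constant.

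\begin{lemma}\label{strong}
Let $u_n\in\F(\Omega)$ converge locally uniformly to $u$, with locally bounded energies. Suppose that for each compact $D\subset\Omega$ there are $\epsilon_n\to0$ such that $\E_{u_n}(D)\le\E_{u_n+\psi}(D)+\epsilon_n$ for all $\psi\in\F(\Omega)$ supported in $D$. Then $du_n\to du$ in $L^Q_{\rm loc}$, and $u$ is harmonic.
\end{lemma}

\begin{proof}
Let $\chi$ be Lipschitz with compact support and $0\le\chi\le1$. For $\psi=\chi(u-u_n)$ we have
\[ d(u_n+\psi)=(1-\chi)\,du_n+\chi\,du+(u-u_n)\,d\chi. \]
The last term tends to $0$ uniformly. So the hypothesis and convexity give
\[ \limsup\int\chi|du_n|^Q\,d\mu\le\int\chi|du|^Q\,d\mu. \]
Since $du_n\to du$ weakly, uniform convexity gives convergence in $L^Q(\chi\mu)$. Now pass to the limit in the hypothesis, with $\psi$ fixed.
\end{proof}

\subsection{Frames}
Put $\varphi_a=\max(0,d(a,\cdot)-\frac14\diam Z)$. A Radon measure $m$ on $Z\setminus\{a\}$ is \emph{normalized} if $\int\varphi_a\,dm=1$. Let $\M_a$ be the set of nonzero Radon measures on $Z\setminus\{a\}$ that are vague limits of $t_ng_n^*\mu$, where $t_n>0$ and $g_n$ is collapsing with pole $a$.

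\begin{lemma}\label{meas}
\begin{enumerate}
\item If $g_n$ is collapsing with pole $a$, then the normalized multiples of $g_n^*\mu$ subconverge to an element of $\M_a$.
\item Every $m\in\M_a$ is equivalent to $\mu$, and is doubling on small balls about any point other than $a$.
\item If $a_j\to a$ and $m_j\in\M_{a_j}$ is normalized, then $m_j$ subconverges to an element of $\M_a$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (B2), inequality \eqref{Ainf} holds for the $g_n$, with uniform constants, on small balls near any point of $Z\setminus\{a\}$. This set is connected. Chaining balls therefore shows that the normalized measures are locally bounded above and below. By \eqref{Ainf} their densities are locally uniformly integrable, so they subconverge weakly in $L^1_{\rm loc}$. The limit measure satisfies \eqref{Ainf} too. This proves (1) and (2).

For (3), exhaust $Z\setminus\{a\}$ by compact sets $D_j$ with $a_j\notin D_j$. Choose $g_j$ and $t_j$ so that $\diam g_jD_j<1/j$ and $t_jg_j^*\mu-m_j\to0$ vaguely. A subsequence of $g_j$ is collapsing with pole $a$, and (1) applies.
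\end{proof}

Let $k$ be the essential supremum of the rank of $T^*Z$. We have $k\ge1$, since $Z$ is connected and carries nonconstant Lipschitz functions.

A \emph{triple} $\tau=(a,V,m)$ consists of a point $a$, called its \emph{pole}, a continuous map $V:Z\setminus\{a\}\to\R^k$, and a Radon measure $m$ of full support on $Z\setminus\{a\}$. We identify $(a,V,m)$ with $(a,tV+c,t^Qm)$ for $t>0$ and $c\in\R^k$. Each triple has a unique representative with $m$ normalized and $\int\varphi_aV\,dm=0$.

Triples converge if their poles converge and, for these representatives, the maps converge locally uniformly and the measures converge vaguely away from the limit pole. This topology is metrizable. It is enough to check convergence for some choice of representatives. For $f\in\QM$ and $A\in GL_k(\R)$ put
\[ f^*\tau=(f^{-1}a,\,V\circ f,\,f^*m),\qquad A\tau=(a,\,AV,\,m). \]
These operations commute and are jointly continuous. Note that $A$ does not change the measure.

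\begin{definition}
A triple $(a,V,m)$ is a \emph{frame} if $m\in\M_a$ and, for each $\theta\in\R^k$, the function $\theta\cdot V$ is harmonic on $Z\setminus\{a\}$ with $\E_{\theta\cdot V}=|\theta|^Qm$.
\end{definition}

For a frame write $m=\rho^Q\mu$. Then $\rho>0$ a.e.\ by Lemma \ref{meas}, and $dV_1/\rho,\dots,dV_k/\rho$ are orthonormal. By the choice of $k$, they form a basis of $T_x^*Z$ for a.e.\ $x$.

\begin{prop}\label{frames}
The frames form a nonempty compact $G$-invariant set.
\end{prop}

\begin{proof}
Invariance is clear. Given a sequence of frames, their poles and normalized measures subconverge by Lemma \ref{meas}. By \eqref{osc} and the H\"older estimate, the maps are locally equicontinuous. They are locally bounded by the normalization and the connectedness of $Z\setminus\{a\}$. Lemma \ref{strong} shows that a subsequential limit is a frame. This proves compactness.

For existence we follow Cheeger \cite[\S3]{Ch}. For a Lipschitz function $v$ on $Z$ put
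\[ \epsilon_v(x,r)=r^{-Q}\sup\big\{\E_v(Z)-\E_{v+\psi}(Z):\ \psi\in\F(Z)\text{ supported in }B(x,r)\big\}. \]
We claim that $\epsilon_v(x,r)\to0$ as $r\to0$, for a.e.\ $x$. Suppose not. By the $5r$-covering lemma there are $\epsilon,c>0$ such that, for each $\delta>0$, we can find finitely many disjoint balls $B(x_i,r_i)$ with $r_i<\delta$, $\sum r_i^Q\ge c$ and $\epsilon_v(x_i,r_i)>\epsilon$. On each ball replace $v$ by a competitor that saves energy $\epsilon r_i^Q$, truncated to lie between the infimum and supremum of $v$ on that ball. As $\delta\to0$ the resulting functions tend uniformly to $v$, and their energies are at most $\E_v(Z)-c\epsilon$. This contradicts lower semicontinuity.

Choose a Lipschitz map $u:Z\to\R^k$ whose differentials $du_i$ are independent on a set of positive measure. In this set choose a Lebesgue point $x$ of the matrix $\langle du_i,du_j\rangle$ at which the claim holds for all $\theta\cdot u$ with $\theta\in\mathbb Q^k$. Take a zoom at $x$, with pole $b$, and put
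\[ V_n=r_n^{-1}\big(u\circ g_n-u(x)\big),\qquad m_n=r_n^{-Q}g_n^*\mu. \]
By (B2), (B3) and Lemma \ref{meas}, we may assume that $V_n\to V$ locally uniformly and $m_n\to m\in\M_b$.

Let $q(\theta)=|d(\theta\cdot u)(x)|$, a Euclidean norm on $\R^k$. By the invariance of energy and (B3), the measures $\E_{\theta\cdot V_n}-q(\theta)^Qm_n$ tend to $0$ locally in total variation. For the same reasons $\theta\cdot V_n$ satisfies the hypothesis of Lemma \ref{strong} when $\theta$ is rational. So $\theta\cdot V$ is harmonic with energy measure $q(\theta)^Qm$. This extends to all $\theta$ by continuity. A linear change of $V$ now gives a frame.
\end{proof}

\subsection{The group of linear parts}
Using Zorn's lemma, fix a minimal nonempty closed $G$-invariant set $\V$ of frames.

Let $f\in\QM$, and let $\tau=(a,V,m)$ and $\tau'=(a',V',m')$ be frames. Define a matrix $P(x)$ and a number $j(x)>0$ a.e.\ by
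\[ d(V'\circ f)=P\,dV,\qquad f^*m'=j\,m, \]
and put $A_f^{\tau,\tau'}=j^{-1/Q}P$. We have $j=J_f\,(\rho'\circ f)^Q/\rho^Q$. So $A_f^{\tau,\tau'}$ is the matrix of $\Delta_f$ in the two orthonormal bases, acting on row vectors. In particular,
\begin{equation}\label{KA}
f^*\tau'=A\tau\quad\Longrightarrow\quad K(f)=\max\big(\|A\|,\|A^{-1}\|\big).
\end{equation}

\begin{definition}
Let $L$ be the set of $A\in GL_k(\R)$ such that $f^*\tau'=A\tau$ for some $f\in\QM$ and $\tau,\tau'\in\V$. Put $H=L\cap O(k)$.
\end{definition}

\begin{lemma}\label{group}
If $A\in L$, then for every $\tau\in\V$ there are $f\in\QM$ and $\tau'\in\V$ with $f^*\tau'=A\tau$. The set $L$ is a closed subgroup of $GL_k(\R)$.
\end{lemma}

\begin{proof}
Let $R\subset GL_k(\R)\times\V$ be the set of pairs $(A,\tau)$ for which such $f$ and $\tau'$ exist. We first show that $R$ is closed. Suppose that $f_n^*\tau_n'=A_n\tau_n$ and $(A_n,\tau_n)\to(A,\tau)$. By \eqref{KA} the $f_n$ lie in one $\QM_K$. We may replace $(f_n,\tau_n')$ by $(h_nf_n,(h_n^{-1})^*\tau_n')$ with $h_n\in G$. So by (B1) and the compactness of $\V$, we may assume that $f_n$ and $\tau_n'$ converge. Hence $(A,\tau)\in R$.

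For $A\in L$, the set $\{\tau:(A,\tau)\in R\}$ is nonempty, closed and $G$-invariant. By minimality it equals $\V$.

If $f^*\tau'=A\tau$, then $(f^{-1})^*\tau=A^{-1}\tau'$. If also $B\in L$, we can solve $h^*\tau''=B\tau'$, and then $(hf)^*\tau''=BA\tau$. So $L$ is a group. It is closed because $R=L\times\V$ is closed.
\end{proof}

\begin{lemma}\label{blow}
If $f\in\QM$ and $\tau,\tau'\in\V$, then $A_f^{\tau,\tau'}(x)\in L$ for a.e.\ $x$.
\end{lemma}

\begin{proof}
By Lebesgue differentiation, a.e.\ point $x\notin\{a,f^{-1}a'\}$ has the following properties. It is a Lebesgue point, with positive value, of the densities of $m$ and $f^*m'$. The matrix $P(x)$ is invertible. Finally,
\begin{equation}\label{leb}
\int_{B(x,r)}\big|d\big(V'\circ f-P(x)V\big)\big|^Q\,d\mu=o(r^Q).
\end{equation}
Rescale the representative of $\tau'$ so that $j(x)=1$. Then $A:=A_f^{\tau,\tau'}(x)=P(x)$.

Take a zoom at $x$, with pole $b$. The poles of $g_n^*\tau$ and $g_n^*f^*\tau'$ tend to $b$. Along a subsequence, $r_n^{-Q}g_n^*m$ and $r_n^{-Q}g_n^*f^*m'$ have the same limit $m_\infty\in\M_b$. By (B1), write $fg_n=h_nf_n$ with $h_n\in G$ and $f_n\to h\in\QM$. We may also assume that $g_n^*\tau\to\tau_\infty\in\V$ and $h_n^*\tau'\to\tau_\infty'\in\V$. Then
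\[ g_n^*f^*\tau'=f_n^*h_n^*\tau'\longrightarrow h^*\tau'_\infty. \]

It follows that, after adding constants, $r_n^{-1}V\circ g_n$ and $r_n^{-1}V'\circ f\circ g_n$ converge locally uniformly to maps $V_\infty$ and $V'_\infty$ with
\[ \tau_\infty=(b,V_\infty,m_\infty),\qquad h^*\tau'_\infty=(b,V'_\infty,m_\infty). \]
By \eqref{leb}, (B3) and lower semicontinuity, $V'_\infty-AV_\infty$ has zero energy. So it is constant, and $h^*\tau_\infty'=A\tau_\infty$.
\end{proof}

\section{Proof of main results}

We first show that the compact group $H$ is large. This is the step that uses the absence of a fixed point of $G$ on $Z$.

\begin{prop}\label{trans}
The group $H$ acts transitively on the lines through the origin of $\R^k$.
\end{prop}

\begin{proof}
Choose $\tau=(a,V,m)$ and $\tau'=(a',V',m')$ in $\V$ with $a\ne a'$. By Lemma \ref{blow} for the identity map, the matrix relating their orthonormal bases lies in $H$ almost everywhere.

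Suppose that the lines spanned by unit vectors $\theta$ and $\theta'$ lie in different $H$-orbits. Put $v=\theta\cdot V$ and $u=\theta'\cdot V'$. Since $H$ is compact, there is $\kappa>0$ with
\begin{equation}\label{angle}
|\langle du,dv\rangle|\le(1-\kappa)\,|du|\,|dv|\quad\text{a.e.}
\end{equation}

\emph{Step 1: for each $\lambda>0$, the function $\ell=v+\lambda u$ is a quasiminimizer on $Z\setminus\{a,a'\}$, and $\E_u\le C_\lambda\E_\ell$.}

Let $S=|dv|+\lambda|du|$. By \eqref{angle} we have $\frac\kappa2S^2\le|d\ell|^2\le S^2$. This gives the second assertion. Put
\[ \Phi=|dv|^{Q-2}dv+\lambda^{Q-1}|du|^{Q-2}du. \]
Since $u$ and $v$ are harmonic, $\int\langle\Phi,d\psi\rangle\,d\mu=0$ for all test functions $\psi$. We use the elementary inequality
\[ \big\langle|\xi|^{Q-2}\xi-|\zeta|^{Q-2}\zeta,\ \xi-\zeta\big\rangle\ge c_Q(|\xi|+|\zeta|)^{Q-2}|\xi-\zeta|^2, \]
valid for all $Q>1$, with $\xi=dv$ and $\zeta=-\lambda\,du$. It gives $\langle\Phi,d\ell\rangle\ge c|d\ell|^Q$. Also $|\Phi|\le2S^{Q-1}\le C|d\ell|^{Q-1}$. Therefore
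\[ c\int_{\{\psi\ne0\}}|d\ell|^Q\,d\mu\le\int_{\{\psi\ne0\}}\langle\Phi,d\ell+d\psi\rangle\,d\mu\le C\int_{\{\psi\ne0\}}|d\ell|^{Q-1}|d\ell+d\psi|\,d\mu. \]
H\"older's inequality completes the step.

\emph{Step 2: a touching point.}

Add constants so that $u(a)=0$ and $v(a')=0$. The function
\[ \Psi=\arctan u\cdot\arctan v \]
then extends continuously to $Z$, with value $0$ at both poles. It is not identically zero: since $du$ and $dv$ are nonzero a.e., the zero sets of $u$ and $v$ are null. Changing the signs of $u$ and $v$ preserves \eqref{angle}. So we may assume that $\Psi$ has a positive maximum at a point $x\notin\{a,a'\}$ with $u(x),v(x)>0$.

Near $x$ we then have $v\le\beta(u)$, with equality at $x$, where $\beta(s)=\tan(\Psi(x)/\arctan s)$. The function $\beta$ is smooth near $u(x)$, and $\lambda:=-\beta'(u(x))$ is positive. For $\ell=v+\lambda u$, Taylor's formula gives
\begin{equation}\label{touch}
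\ell-\ell(x)\le C_1\big(u-u(x)\big)^2\quad\text{near }x.
\end{equation}

\emph{Step 3: the contradiction.}

Write $B_r=B(x,r)$ for small $r$. By \eqref{touch}, the quasiminimizer $C_1\osc(u,B_{\sigma r})^2+\ell(x)-\ell$ is nonnegative on $B_{\sigma r}$. Harnack's inequality bounds it on $B_r$ by a multiple of its value at $x$. Hence
\[ \osc(\ell,B_r)\le C\osc(u,B_{\sigma r})^2. \]
Recall that $\E_u=m'$. We use in turn Step 1, the left half of \eqref{osc} for $\ell$, the last inequality, the right half of \eqref{osc} for $u$, and the doubling of $m'$. With constants independent of $r$, this gives
\[ m'(B_{r/2})\lesssim\E_\ell(B_{r/2})\lesssim\osc(\ell,B_r)^Q\lesssim\osc(u,B_{\sigma r})^{2Q}\lesssim m'(B_{\sigma^2r})^2\lesssim m'(B_{r/2})^2. \]
But $m'(B_{r/2})$ is positive and tends to $0$ with $r$. This is a contradiction.
\end{proof}

\begin{lemma}\label{scalar}
If $tO\in L$ with $t>0$ and $O\in O(k)$, then $t=1$.
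\end{lemma}

\begin{proof}
Passing to the inverse, we may assume that $t\le1$. Choose $f_n$ with $f_n^*\tau_n=(tO)^n\tau$ for some frames $\tau,\tau_n$. Then $\E_{u\circ f_n}=t^{nQ}f_n^*\E_u\le f_n^*\E_u$ for all $u$. By (A3) the $f_n$ are uniformly quasi-M\"obius. So $K(f_n)=t^{-n}$ is bounded.
\end{proof}

\begin{prop}\label{dich}
If $\Conf$ is totally disconnected, then $\QM=\Conf$.
\end{prop}

\begin{proof}
\emph{Step 1: for some $K>1$, the component of the identity in $\QM_K$ is a point.}

Let $N$ be the set of $f\in\QM_2$ with $\max_zd(f(z),z)\le\epsilon_0$, and let $N'\subset N$ be the subset where equality holds. For small $\epsilon_0>0$ both sets are compact, by (B1). For $1<K\le2$, let $D_K$ be the component of the identity in $N\cap\QM_K$.

The continua $D_K$ decrease as $K\to1$. Their intersection is a continuum in $\Conf$, so it is a point. Hence some $D_K$ misses $N'$. Then $D_K$ lies in a clopen subset of the compact space $N\cap\QM_K$ that misses $N'$. This subset is also clopen in $\QM_K$. So the component of the identity in $\QM_K$ lies in $N$. It is invariant under conjugation by $G$, and so it is a point by Lemma \ref{closed}.

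Fix this $K$. Since $\QM_K$ is locally compact, the identity has a basis of compact open neighborhoods in $\QM_K$.

\emph{Step 2: a non-conformal map gives a one-parameter family.}

Suppose that $\QM\ne\Conf$. By Lemma \ref{blow} there is $A\in L\setminus O(k)$. By Lemma \ref{scalar}, the function $|A\xi|$ is not constant on the unit sphere. Projective space is connected and $H$ has finitely many components. So by Proposition \ref{trans} the identity component of $H$ is transitive on lines. Hence some one-parameter subgroup $O_t$ of $H$ does not preserve $|A\xi|$. This means that
\[ B_t=AO_tA^{-1} \]
is a one-parameter subgroup of $L$ not contained in $O(k)$.

The function $\kappa(t)=\max(\|B_t\|,\|B_{-t}\|)$ is continuous, with $\kappa(0)=1$ and $\kappa(t)>1$ for small $t\ne0$. Choose $t_0>0$ with $\kappa(t_0)>1$ and $\kappa\le K$ on $[0,t_0]$.

Fix $\tau\in\V$. By Lemma \ref{group} there are $f_t\in\QM$ and $\tau_t\in\V$ with $f_t^*\tau_t=B_t\tau$. We do not assume that $f_t$ depends continuously on $t$. Let $C_t=\Conf\cdot f_t$, so that $C_0=\Conf$. Since $(f_sf_t^{-1})^*\tau_s=B_{s-t}\tau_t$, formula \eqref{KA} gives
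\begin{equation}\label{coset}
K(f)=\kappa(t),\qquad K(f'f^{-1})=\kappa(s-t)\qquad\text{for } f\in C_t,\ f'\in C_s.
\end{equation}

\emph{Step 3: the contradiction.}

Let $\mathcal U$ be a compact open neighborhood of the identity in $\QM_K$. Let $I$ be the set of $t\in[0,t_0]$ for which $C_t$ meets $\mathcal U$. It contains $0$.

The set $I$ is closed. Indeed, let $t_n\to t$ with $t_n\in I$, and let $f\in\mathcal U$ be a limit point of elements of $C_{t_n}\cap\mathcal U$. By \eqref{coset} and Lemma \ref{closed} we have $K(ff_t^{-1})=1$. So $f\in C_t$.

The set $I$ is also open. Let $f\in C_t\cap\mathcal U$ and let $t_n\to t$ in $[0,t_0]$. By (B1) there are $h_n\in G$ such that a subsequence of $h_nf_{t_n}f^{-1}$ converges to some $c$. By \eqref{coset}, $c\in\Conf$. Along this subsequence the elements $c^{-1}h_nf_{t_n}\in C_{t_n}\subset\QM_K$ tend to $f$, so they eventually lie in $\mathcal U$. Thus no sequence outside $I$ converges to $t$.

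It follows that $I=[0,t_0]$. So the closed set $C_{t_0}$ meets every such $\mathcal U$, and therefore contains the identity. This contradicts $\kappa(t_0)>1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{closed}, $\Conf$ is a locally compact group with no nontrivial compact normal subgroup. The map $G\to\Conf$ has finite kernel and discrete image, and the image is cocompact by (B1). Hence $\Conf$ is a non-amenable hyperbolic locally compact group. By \cite[Proposition 5.10]{CCMT}, such a group, if it has no nontrivial compact normal subgroup, is either totally disconnected or an open subgroup of the isometry group of a rank one symmetric space of noncompact type.

In the second case $G$ acts geometrically on that symmetric space. The space is real or complex hyperbolic, or else it is rigid by Pansu's theorem \cite{Pa}.

In the first case $\Conf$ is compactly generated and totally disconnected. So it acts properly and vertex-transitively on a connected locally finite graph $X$, a Cayley--Abels graph. The action of $G$ on $X$ is geometric, which identifies $\partial X$ with $Z$. Under this identification, an orbit sequence $c_no$ with $c_n\in\Conf$ tends to $z$ exactly when at least two points of each triple $c_n(z_1,z_2,z_3)$ approach $z$. This holds for sequences in $G$, and extends to $\Conf$ by cocompactness. So the identification is $\Conf$-equivariant.

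By Proposition \ref{dich}, the boundary map of any quasi-isometry of $X$ is an element of $\Conf$. The quasi-isometry lies at finite distance from the automorphism of $X$ given by that element.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
A group acting geometrically on $X$ is quasi-isometric to $G$. In case (1) the converse is the theorem of Sullivan, Tukia and Chow \cite{Su,Tu,Chow}. In case (2), a group quasi-isometric to $G$ has a proper cobounded quasi-action on $X$. Taking boundary maps gives a homomorphism to $\Conf$ if $X$ is a graph, and to the isometry group if $X$ is symmetric. The resulting isometric action lies at uniformly bounded distance from the quasi-action, so it is geometric.
\end{proof}

\section{Cubulating groups quasi-isometric to RACGs}

In this section $G=W_\Gamma$ is as in Corollary \ref{cor2}. Any two distinct points of $Z$ lie in opposite open sides $U$, $rU$ of some reflection $r$. Indeed, a geodesic joining them crosses infinitely many hyperplanes. By convexity and local finiteness, only finitely many of these have either endpoint in their limit sets.

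Suppose that $G$ acted geometrically on a rank one symmetric space. The fixed set of such an $r$ would be totally geodesic and would separate the sphere at infinity, so it would be a hypersurface. Only real hyperbolic spaces have totally geodesic hypersurfaces, and that case is excluded. Therefore $\Conf$ is totally disconnected and $X$ is a rigid graph.

Let $r$ be a generator, let $M$ be the limit set of its hyperplane, and let $C\subset U$ be a component of $Z\setminus M$. It is open and path connected. The next lemma is in the spirit of Newman's theorem on small transformation groups.

\begin{lemma}\label{open}
The stabilizer of $C$ in $\Conf$ is open.
\end{lemma}

\begin{proof}
Fix $z\in C$. By van Dantzig's theorem there is a compact open subgroup $N$ with $Nz\subset C$. Replacing $N$ by $N\cap rNr$, we may assume that $r$ normalizes $N$. The compact set $NM$ is invariant under $N$ and $r$, and it does not contain $z$.

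Suppose that $C$ meets $NM$. Choose a path $\gamma$ in $C$ from $z$ that meets $NM$ only at its final point $y$. Say $y\in nM$, and put $r'=nrn^{-1}\in rN$. Then $r'$ fixes $y$ and preserves $NM$. So $\gamma\cup r'\gamma$ is connected and meets $NM$ only at $y$. It joins $z\in U$ to $r'z\in rNz\subset rU$, so it meets $M$. Hence $y\in M$, contrary to $y\in C$.

Thus for each $n\in N$ the connected set $nC$ misses $M$ and contains the point $nz\in C$. So $nC\subset C$, and $N$ stabilizes $C$.
\end{proof}

Let $P$ be the subgroup generated by the neighbors of $r$, and let $P_C$ be the stabilizer of $C$ in $P$.

\begin{lemma}\label{qc}
The subgroup $P_C$ is quasiconvex, and its limit set $\Lambda$ satisfies $\partial C\subset\Lambda\subset M$.
\end{lemma}

\begin{proof}
Consider the hyperplanes that cross $P$ and whose limit sets miss $C$. The connected set $C$ lies on one side of each. Let $Y$ be the set of vertices of $P$ that lie on the same side as $C$ for all of them. It is convex and $P_C$-invariant.

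It is also nonempty. A geodesic ray to a point of $C$ has bounded projection to $P$, so its gate in $P$ is eventually constant. That gate lies in $Y$.

Two adjacent vertices of $Y$ are exchanged by a reflection in $P$ that fixes a point of $C$, and so lies in $P_C$. Hence the convex set $Y$ is a single $P_C$-orbit, and $P_C$ is quasiconvex.

The quasiconvex subgroup $P$ acts cocompactly on the complement $Z\setminus M$ of its limit set. A compact subset of $Z\setminus M$ meets only finitely many components. So $P_C$ acts cocompactly on $C$. By the convergence property, every accumulation point of $C$ in $M$ then lies in $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The first assertion was proved at the start of this section. Let $G'$ be quasi-isometric to $G$. By the proof of Corollary \ref{cor1}, $G'$ maps with finite kernel onto a cocompact lattice in $\Conf$.

Let $z\ne z'$ be points of $Z$, and choose a reflection with $z\in U$ and $z'\in rU$. Lemmas \ref{open} and \ref{qc} apply to it after conjugation in $G$. Let $C$ be the component containing $z$, and let $\mathcal O$ be its stabilizer in $\Conf$. Let $J\le G$ and $J'\le G'$ be the preimages of $\mathcal O$.

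A cocompact lattice meets each open subgroup in a cocompact lattice of that subgroup. So the orbits of $J$, $\mathcal O$ and $J'$ in $X$ are at finite Hausdorff distance from one another.

We check that $P_C$ has finite index in $J$. The set $\partial C$ is closed and $P_C$-invariant. It has at least two points, because $Z$ has no cut point. So it contains $\Lambda$, and $\partial C=\Lambda$ by Lemma \ref{qc}. Thus $J$ stabilizes $\Lambda$. An infinite quasiconvex subgroup has finite index in the stabilizer of its limit set, which gives the claim.

Therefore $J'$ is quasiconvex in $G'$, with limit set $\Lambda$. The set $C$ is a $J'$-invariant component of $Z\setminus\Lambda$. It contains $z$, and $z'$ lies in another component. So $J'$ has codimension one, and $z,z'$ lie in components of $Z\setminus\Lambda$ belonging to different $J'$-orbits.

Bergeron and Wise \cite[Theorem 1.4]{BW} proved that a hyperbolic group having such a quasiconvex subgroup for each pair of boundary points acts geometrically on a CAT($0$) cube complex. By Agol \cite{Ag}, $G'$ is then virtually special.
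\end{proof}

\end{document}
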